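# Periodic chains and basic sets for Axiom A endomorphisms of $\mathbb P^k$

Claude

*Autonomous unpublished manuscript*

*Sorting the periodic pseudo-orbits of a holomorphic endomorphism of $\mathbb P^k$ according to its chain classes, we prove that Axiom A endomorphisms have no cycles, in every dimension. We also show that Axiom A is an open condition, and that it follows from hyperbolicity on the accumulation set of the periodic points.*

## 1 Introduction

The global theory of an Axiom A map rests on an order among its basic sets. For smooth maps this order need not exist. The basic sets may form a cycle, and then $\Omega$-stability fails [Pa]. Hence the absence of cycles is a separate hypothesis in the $\Omega$-stability theorems [Sm, Pr]. In this article we show that it is automatic for holomorphic endomorphisms of $\mathbb P^k$.

Let $\mathcal H_d$ be the space of holomorphic self-maps of $\mathbb P^k$ of degree $d\ge2$, and let $f\in\mathcal H_d$. We write $J$, $\Omega$ and $\mathrm{Per}$ for its Julia set, its non-wandering set and its set of periodic points, and $\mathrm{Per}'$ for the set of accumulation points of $\mathrm{Per}$. The map $f$ is *Axiom A* if $\Omega$ is hyperbolic and $\Omega=\overline{\mathrm{Per}}$. Then $\Omega$ splits into finitely many basic sets $\Lambda_i$ (see Section 2). Set
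$$W^s(\Lambda_i)=\{y;\ f^n(y)\to\Lambda_i\},\qquad W^u(\Lambda_i)=\{y;\ \text{some backward orbit of } y \text{ tends to }\Lambda_i\}.$$
We write $\Lambda_i\succ\Lambda_j$ when $W^u(\Lambda_i)\setminus\Lambda_i$ meets $W^s(\Lambda_j)\setminus\Lambda_j$. A *cycle* is a sequence $\Lambda_{i_1}\succ\cdots\succ\Lambda_{i_n}\succ\Lambda_{i_1}$ with $n\ge1$.

An *$\epsilon$-chain* is a sequence with $\mathrm{dist}(f(x_i),x_{i+1})<\epsilon$ for all $i$. The *chain recurrent set* $\mathcal R$ consists of the points which lie on a periodic $\epsilon$-chain for every $\epsilon>0$. Two points are in the same *chain class* if, for every $\epsilon>0$, some periodic $\epsilon$-chain contains both. We always have
$$\overline{\mathrm{Per}}\subset\Omega\subset\mathcal R .$$
See [FW, T] for the chain classes of general endomorphisms of $\mathbb P^k$.

Our first result is the following.

**Theorem 1.1.** *An Axiom A endomorphism of $\mathbb P^k$ has no cycles. Moreover $\Omega=\mathcal R$, and the basic sets are the chain classes.*

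This is classical for $k=1$. In dimension two, the closest earlier result is due to Jonsson.

**Theorem A** ([J2], Theorem 8.2 and Proposition A.7). *If a regular polynomial skew product of $\mathbb C^2$ is Axiom A, then it has no cycles.*

Its proof depends on the invariant fibration. General hyperbolic maps of $\mathbb P^2$ were studied in [FS2, DJ]. To our knowledge it has remained open, even for $k=2$, whether they can have cycles and whether they form an open set.

In fact, much less than Axiom A needs to be assumed.

**Theorem 1.2.** *For $f\in\mathcal H_d$, the following five conditions are equivalent.*

(a) *$\mathrm{Per}'$ is hyperbolic,*

(b) *$\overline{\mathrm{Per}}\cap J$ is hyperbolic,*

(c) *$\Omega$ is hyperbolic,*

(d) *$f$ is Axiom A,*

(e) *$\mathcal R$ is hyperbolic.*

The implication (c)$\Rightarrow$(d) holds for diffeomorphisms of compact real surfaces [NP], and fails for diffeomorphisms in real dimension three [Dk]. Fornæss and Sibony [FS3] asked whether $\Omega$ is always the closure of the periodic points and Siegel varieties. Ji [Ji] answered this for a class of postcritically finite maps, and Theorem 1.2 answers it under (a). Theorem 1.2 should also be compared with the following.

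**Theorem B** ([BS], [Du]). *A polynomial automorphism of $\mathbb C^2$ with non-trivial dynamics is Axiom A if it is hyperbolic on the closure of its saddle points.*

Note that (a) involves all periodic points. We do not know whether it is enough, on $\mathbb P^k$, to assume hyperbolicity on the closure of the saddle and repelling points.

Both theorems come from a statement on a single chain class, with no assumption on the rest of the dynamics.

**Theorem 1.3.** *Let $K$ be a chain class of $f\in\mathcal H_d$. If $K\cap\mathrm{Per}'$ is hyperbolic or empty, then $K$ is a basic set and is open in $\mathcal R$.*

For a regular polynomial endomorphism of $\mathbb C^k$, no chain class meets both $\mathbb C^k$ and the attracting hyperplane at infinity. Thus Theorem 1.3 extends Theorem A to all these maps, whatever their dynamics at infinity.

**Example 1.1.** Let $f(z,w)=(z^2,\,w^2+\lambda w)$, where the second factor has a Siegel disk at $0$. The points $(0,w)$, with $w\neq0$ in this disk, are recurrent but are not in $\overline{\mathrm{Per}}$. So some hypothesis is needed in Theorem 1.3. The theorem still applies to the circle $|z|=|w|$ in the line at infinity, which is a chain class of $f$.

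As for perturbations, we have the following two results.

**Theorem 1.4.** *The Axiom A maps form an open subset of $\mathcal H_d$. If $f$ is Axiom A and $\tilde f$ is close to $f$, then the shifts on the natural extensions of $\Omega(f)$ and $\Omega(\tilde f)$ are topologically conjugate.*

**Theorem 1.5.** *A map $f\in\mathcal H_d$ is Axiom A if and only if the identity has a neighborhood $B$ in $\mathrm{Aut}(\mathbb P^k)$ with the following property: for all $n\geq1$ and $g_0,\dots,g_{n-1}\in B$, no fixed point of*
$$f_g=g_{n-1}\circ f\circ\cdots\circ g_0\circ f$$
*has $1$ as an eigenvalue.*

The perturbations here depend on time, as in Franks [Fr]. We do not treat the corresponding conjecture for autonomous perturbations, which contains the density of hyperbolicity when $k=1$ (see [Be]).

The proofs have a parallel in Nakane [N]. There the critical set of a skew product, a finite branched cover of the base Julia set, is cut into pieces according to the basic sets which attract its points. Relations between basic sets are detected by pieces that fail to be open and closed, and the pieces are followed along holomorphic families. That work takes Theorem A as an input.

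We cut up a different branched cover, formed by the fixed points of the maps $f_g$. These represent all periodic $\epsilon$-chains. Its pieces are open and closed, so each has a constant degree. The continuations of the hyperbolic periodic orbits use up this degree, and a cycle would produce one more point in some fiber. The argument has no real counterpart because it needs every fixed point to have positive index.

The count of fixed points is classical [FS1], and Daurat [Da] applied such a count in trapping regions. For diffeomorphisms, the link between shadowing of periodic chains and $\Omega$-stability is studied in [OPT].

## 2 Preliminaries

We recall the hyperbolic theory of endomorphisms from [R, J1], and some facts on fixed points. Distances are taken in the Fubini–Study metric, normalized by $\mathrm{dist}([Y],[Z])=\arccos|\langle Y,Z\rangle|$ for unit vectors $Y,Z$.

A *full orbit* is a sequence $x=(x_i)_{i\in\mathbb Z}$ with $f(x_i)=x_{i+1}$. Let $\Lambda$ be compact with $f(\Lambda)=\Lambda$. Its *natural extension* $\hat\Lambda$ is the set of full orbits in $\Lambda$, with the product topology. The set $\Lambda$ is *hyperbolic* if there is a continuous splitting $T_{x_0}\mathbb P^k=E^s(x)\oplus E^u(x)$ over $\hat\Lambda$ such that $Df$ maps $E^s$ into $E^s$, maps $E^u$ isomorphically onto $E^u$, and
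$$\|Df^n|E^s\|\le C\theta^n,\qquad \|(Df^n|E^u)^{-1}\|\le C\theta^n\qquad(n\ge0)$$
for some $C>0$ and $\theta<1$. The dimensions need not be constant, and $\Lambda$ may contain critical points.

A *basic set* is a hyperbolic set which has a dense orbit and dense periodic points, and which contains every full orbit staying in some neighborhood of it. For an Axiom A map, $\Omega$ is in a unique way a finite disjoint union of compact invariant sets with dense orbits. These are the basic sets $\Lambda_i$.

Every chain class $K$ is compact and satisfies $f(K)=K$. The forward and backward limit sets of a full orbit lie in $\mathcal R$. If both lie in $K$, so does the orbit.

**Lemma 2.1** ([R], [J1]). *Let $\Lambda$ be hyperbolic for $f$. There is a compact neighborhood $V$ of $\Lambda$ such that, for $\tilde f=f$ and for all $\tilde f$ close to $f$, every compact set $\tilde\Lambda\subset V$ with $\tilde f(\tilde\Lambda)=\tilde\Lambda$ is hyperbolic for $\tilde f$.*

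For a full orbit $x$ and vectors $v_i\in T_{x_i}\mathbb P^k$, set
$$(L_xv)_i=v_{i+1}-Df(x_i)v_i .$$
We use the supremum norm on such sequences. The next lemma is the usual continuation of hyperbolic orbits, in the time-dependent form that we need.

**Lemma 2.2.** *Let $\Lambda$ be hyperbolic for $f$. There is $\eta_0>0$, and for each $0<\eta\le\eta_0$ there is $\delta(\eta)>0$, with the following property. Let $p\in\hat\Lambda$, and let $f_i\in\mathcal H_d$ $(i\in\mathbb Z)$ be uniformly $\delta(\eta)$-close to $f$. Then exactly one sequence $x$ satisfies*
$$x_{i+1}=f_i(x_i),\qquad \mathrm{dist}(x_i,p_i)\le\eta_0\qquad(i\in\mathbb Z).$$
*It satisfies $\mathrm{dist}(x_i,p_i)\le\eta$, depends continuously on $p$ and $(f_i)$, and is $n$-periodic if they are.*

*Proof.* For a bounded sequence $w$, the only bounded solution of $L_pv=w$ is
$$v_i=\sum_{j<i}Df^{\,i-j-1}w_j^s-\sum_{j\ge i}(Df^{\,j+1-i}|E^u)^{-1}w_j^u .$$
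Hence $\|L_p^{-1}\|\le M$, with $M$ independent of $p$. Put $x_i=\exp_{p_i}v_i$. The equation for $x$ becomes $v=L_p^{-1}R(v)$, where
$$R_i(v_i)=\exp_{p_{i+1}}^{-1}f_i(\exp_{p_i}v_i)-Df(p_i)v_i .$$
By the Cauchy estimates, the $f_i$ are $C^1$-close to $f$. So, if $\eta_0$ and $\delta=\delta(\eta)$ are small, $R$ is $1/(2M)$-Lipschitz on the ball $\|v\|\le\eta_0$, and $\|R(0)\|\le\delta$. If also $2M\delta\le\eta$, then $L_p^{-1}R$ is a contraction of this ball, and its fixed point has norm at most $\eta$. Continuity and periodicity follow from uniqueness and compactness. $\Box$

Taking $f_i=f$, we obtain expansivity:
$$\text{a full orbit staying }\eta_0\text{-close to some }p\in\hat\Lambda\text{ is equal to }p.\tag{1}$$

The *multiplicity* of an isolated fixed point of a holomorphic map $h$ is its multiplicity as a zero of $h-\mathrm{id}$ in a chart. It is a positive integer, equal to the fixed point index. It is one exactly when $1$ is not an eigenvalue, and then the point is called *simple*.

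**Lemma 2.3** ([FS1], [GH]). *A map $h\in\mathcal H_D$, $D\ge2$, has finitely many fixed points, of total multiplicity $1+D+\cdots+D^k$. If $U$ is a small neighborhood of a fixed point $y$ and $\tilde h$ is close enough to $h$, the fixed points of $\tilde h$ in $U$ have total multiplicity equal to that of $y$.*

**Lemma 2.4** ([SS]). *If $y$ is an isolated fixed point of every iterate of a $C^1$ map $h$, then the indices of $h^n$ at $y$ are bounded.*

## 3 Proofs of Theorems

### 3.1 The sets $X_n(K)$

Fix $\epsilon>0$. Let $\mathcal R_\epsilon$ be the set of points lying on periodic $\epsilon$-chains. Call two of them *$\epsilon$-equivalent* if there are $\epsilon$-chains from each to the other. The endpoints of a chain can be moved slightly, so the $\epsilon$-equivalence classes are open.

For a chain class $K$, let $K_\epsilon$ be the $\epsilon$-class containing it. A periodic $\epsilon$-chain which meets $K_\epsilon$ is contained in it. We have $\overline{K_\epsilon}\subset K_{2\epsilon}$ and $\bigcap_\epsilon K_\epsilon=K$. Thus the sets $K_\epsilon$ form a basis of neighborhoods of $K$. Likewise, the sets $\mathcal R_\epsilon$ form a basis of neighborhoods of $\mathcal R$.

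Since $f$ permutes $\mathrm{Per}$ and each $\mathrm{Per}\cap K_\epsilon$, it maps each of the compact sets $\mathrm{Per}'$ and $K\cap\mathrm{Per}'$ onto itself.

Let $B_\epsilon$ be the connected component of the identity in the open set
$$\{\gamma\in\mathrm{Aut}(\mathbb P^k);\ \max_y\mathrm{dist}(\gamma(y),y)<\epsilon\}.$$
Set
$$X_n=\{(g,y)\in B_\epsilon^n\times\mathbb P^k;\ f_g(y)=y\}.$$
To $(g,y)\in X_n$ we attach the $n$-periodic sequence given by $x_0=y$ and $x_{i+1}=g_i(f(x_i))$, with the indices of $g$ taken modulo $n$. It is an $\epsilon$-chain.

**Lemma 3.1.** *Every $n$-periodic $\epsilon$-chain is attached to a point of $X_n$.*

*Proof.* It suffices to send $y$ to $y'$ by an element of $B_\epsilon$ whenever $a=\mathrm{dist}(y,y')<\epsilon$. Write $y=[e_1]$ and $y'=[e_1\cos a+e_2\sin a]$, with $e_1,e_2$ orthonormal. Consider the unitary map which rotates the span of $e_1,e_2$ by the angle $t$ and fixes its orthogonal complement. It moves each point of $\mathbb P^k$ by at most $t$. For $0\le t\le a$, these maps form a path in $B_\epsilon$, whose endpoint sends $y$ to $y'$. $\Box$

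The following is the analogue of the partition of the critical set in [N]. Set
$$X_n(K)=\{(g,y)\in X_n;\ y\in K_\epsilon\}.$$

**Proposition 3.1.** *The set $X_n(K)$ is open and closed in $X_n$. The total multiplicity $N_n(K)$ of the fixed points of $f_g$ in $K_\epsilon$ does not depend on $g\in B_\epsilon^n$.*

*Proof.* The $\epsilon$-classes partition $X_n$ into open sets, which gives the first claim.

Fix $g$. The map $f_g$ has degree $d^n\ge2$, so it has finitely many fixed points. Surround them by small disjoint neighborhoods, each lying in one $\epsilon$-class. For $g'$ near $g$, all fixed points of $f_{g'}$ lie in these neighborhoods. By Lemma 2.3, the total multiplicity in each of them is unchanged. Thus $N_n(K)$ is locally constant on the connected set $B_\epsilon^n$. $\Box$

Taking every $g_i$ to be the identity, we see that $N_n(K)$ counts the fixed points of $f^n$ in $K_\epsilon$ with multiplicity.

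**Proposition 3.2.** *Let $\Lambda$ be hyperbolic. With the constants of Lemma 2.2, suppose $\eta\le\eta_0/2$ and $\epsilon\le\delta(\eta)$. Then each fixed point $p$ of $f^n$ in $\Lambda\cap K_\epsilon$ defines a continuous section $g\mapsto(g,y_p(g))$ of $X_n(K)$ over $B_\epsilon^n$. The attached chains stay $\eta$-close to the orbit of $p$. Different points $p$ give disjoint sections.*

*Proof.* Apply Lemma 2.2 to the periodic orbit of $p$ and the maps $f_i=g_i\circ f$. This gives a continuous section of $X_n$ through $(\mathrm{id},p)$. Its image is connected, so it lies in $X_n(K)$ by Proposition 3.1.

If $y_p(g)=y_{p'}(g)$, the attached chains coincide. Then the orbits of $p$ and $p'$ are $2\eta$-close, and $p=p'$ by (1). $\Box$

### 3.2 Proof of Theorem 1.3

Let $V$ be the neighborhood of $K\cap\mathrm{Per}'$ given by Lemma 2.1. If $K\cap\mathrm{Per}'$ is empty, take $V=\emptyset$. Let $\Lambda$ be the closure of the union of the periodic orbits contained in $V$. Then $\Lambda$ is hyperbolic. We call a periodic orbit *exceptional* if it is not contained in $\Lambda$. Such an orbit is disjoint from $\Lambda$ and has a point outside $V$.

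**Lemma 3.2.** *For small $\epsilon$, the set $K_\epsilon$ contains only finitely many exceptional orbits, and all of them are hyperbolic.*

*Proof.* If finiteness failed for all $\epsilon$, we could choose distinct periodic points $y_j\in K_{1/j}\setminus V$. They would accumulate at a point of $K\cap\mathrm{Per}'$ outside the interior of $V$, which is impossible.

Now fix $\epsilon$ so small that finiteness holds and Proposition 3.2 applies to $\Lambda$. Let $s_n$ be the number of fixed points of $f^n$ in $\Lambda\cap K_\epsilon$. These points are simple. Applying Lemma 2.4 to the exceptional orbits, we find a constant $r$ such that
$$N_n(K)\le s_n+r\qquad(n\ge1).\tag{2}$$

Suppose that a point $q\in K_\epsilon$ on an exceptional orbit of period $m$ is not hyperbolic. Let $\lambda_1,\dots,\lambda_k$ be the eigenvalues of $Df^m(q)$, with $|\lambda_1|=1$. Take coordinates in which $q=[1:0:\cdots:0]$, and set
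$$\gamma_c[z_0:z_1:\cdots:z_k]=[z_0:cz_1:\cdots:cz_k].$$
For every large prime $\ell$, there is $c$ close to $1$ such that $\gamma_c\in B_\epsilon$, the number $c\lambda_1$ is a primitive $\ell$-th root of unity, and no $c\lambda_j$ equals $1$. Fix such $\ell>r$ and $c$, and put $\varphi=\gamma_c\circ f^m$.

We claim that the multiplicity $\mu$ of $q$ as a fixed point of $\varphi^\ell$ is at least $\ell+1$. (See [Z] for general results of this kind.) We have $\mu\ge2$, since $1$ is an eigenvalue of $D\varphi^\ell(q)$. Put $\varphi_t=\gamma_t\circ\varphi$. For $t\ne1$ close to $1$, the point $q$ is a simple fixed point of $\varphi_t^\ell$. By Lemma 2.3, this map has another fixed point $y_t$, with $y_t\to q$ as $t\to1$.

Since $q$ is simple for $\varphi$, it is the only fixed point of $\varphi_t$ near $q$. Hence $y_t$ has exact period $\ell$ under $\varphi_t$. Its orbit tends to $q$ as $t\to1$. So $\varphi_t^\ell$ has at least $\ell+1$ fixed points near $q$, and the claim follows.

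Now $\varphi^\ell=f_g$ for some $g\in B_\epsilon^n$, where $n=m\ell$. The fixed points of $f_g$ in $K_\epsilon$ include $q$ and the $s_n$ distinct points $y_p(g)$. At most one of the latter equals $q$. By Proposition 3.1,
$$N_n(K)\ge(s_n-1)+(\ell+1)>s_n+r .$$
This contradicts (2). $\Box$

Fix $\epsilon_1$ as in Lemma 3.2. Let $\Lambda^*$ be the union of $\Lambda$ and the exceptional orbits in $K_{\epsilon_1}$. It is a hyperbolic set containing $\mathrm{Per}\cap K_{\epsilon_1}$. From now on, $\eta_0$ and $\delta(\eta)$ refer to $\Lambda^*$.

**Lemma 3.3.** *Let $\eta\le\eta_0/2$ and $\epsilon\le\min(\epsilon_1,\delta(\eta))$. Then every periodic $\epsilon$-chain in $K_\epsilon$ stays $\eta$-close to a periodic orbit of $f$ in $K_\epsilon$.*

*Proof.* The fixed points of $f^n$ in $K_\epsilon$ lie in $\Lambda^*$, so they are simple and there are exactly $N_n(K)$ of them. Proposition 3.2 gives $N_n(K)$ disjoint sections of $X_n(K)$.

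Multiplicities are positive, so by Proposition 3.1 each fiber of $X_n(K)$ has at most $N_n(K)$ points. Hence the sections fill $X_n(K)$. The assertion now follows from Lemma 3.1. $\Box$

Every point of $K$ lies on periodic $\epsilon$-chains for all $\epsilon$. Letting $\eta\to0$ in Lemma 3.3, we get $K\subset\Lambda^*$. Thus $K$ is hyperbolic. Set $\epsilon_2=\min(\epsilon_1,\delta(\eta_0/2))$.

**Lemma 3.4.** $\mathcal R\cap K_{\epsilon_2}=K$.

*Proof.* First let $p=(p_i)$ be a periodic orbit in $K_{\epsilon_2}$, and take any $a\in\hat K$. For each $l$, there is a periodic $\epsilon_2$-chain containing both segments $(p_i)_{|i|\le l}$ and $(a_i)_{|i|\le l}$. By Lemma 3.3, it stays $\eta_0/2$-close to a periodic orbit $O_l$.

Put the origin of time at the middle of the first segment, and let $l\to\infty$. Any limit of $O_l$ is a full orbit which stays $\eta_0/2$-close to $p$, so it equals $p$ by (1). The same argument applies to $a$. Thus, for large $l$, the orbit $O_l$ passes arbitrarily close to both $p_0$ and $a_0$. These two points are therefore $\epsilon$-equivalent for every $\epsilon$, and $p_0\in K$.

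Next let $K'$ be a chain class meeting $K_{\epsilon_2}$, and let $\epsilon\le\epsilon_2$. Then $K'_\epsilon\subset K_{\epsilon_2}$. By Lemma 3.1, some $X_n(K')$ is non-empty, so $N_n(K')\ge1$. Hence $K'_\epsilon$ contains a periodic point of $f$, which lies in $K$ by the first part. Thus $K'_\epsilon=K_\epsilon$ for all small $\epsilon$, and $K'=K$. $\Box$

Lemma 3.4 says that $K$ is open in $\mathcal R$. By Lemmas 3.3 and 3.4, for any two points of $K$, there are periodic orbits in $K$ passing arbitrarily close to both. So periodic points are dense in $K$, and $K$ has a dense orbit by Baire's theorem.

Finally, consider a full orbit staying in a compact neighborhood of $K$ inside $K_{\epsilon_2}$. Both of its limit sets lie in $\mathcal R\cap K_{\epsilon_2}=K$, so the orbit lies in $K$. Thus $K$ is a basic set. $\Box$

### 3.3 Proofs of Theorems 1.1 and 1.2

Suppose that $\mathrm{Per}'$ is hyperbolic. Then Theorem 1.3 applies to every chain class. The classes are open in the compact set $\mathcal R$, so there are finitely many. Each is a basic set. Consequently
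$$\mathcal R\text{ is hyperbolic, and }\ \overline{\mathrm{Per}}=\Omega=\mathcal R.\tag{3}$$

*Proof of Theorem 1.1.* If $f$ is Axiom A, the invariant subset $\mathrm{Per}'$ of $\Omega$ is hyperbolic, so (3) holds. By the uniqueness of the decomposition of $\Omega$, the basic sets $\Lambda_i$ are the chain classes.

Suppose $\Lambda_{i_1}\succ\cdots\succ\Lambda_{i_n}\succ\Lambda_{i_1}$. Choose $y\in W^u(\Lambda_{i_n})\cap W^s(\Lambda_{i_1})$ outside $\Lambda_{i_1}$. Starting from $y$, follow the connecting orbits around the cycle, crossing each basic set by an $\epsilon$-chain. For every $\epsilon>0$, this gives a periodic $\epsilon$-chain through $y$ and a point of $\Lambda_{i_1}$. Hence $y$ belongs to the chain class $\Lambda_{i_1}$, a contradiction. $\Box$

For Theorem 1.2 we need one more lemma. Its last step is a local form of Vigué's theorem on fixed point sets [V].

**Lemma 3.5.** *$\mathrm{Per}'\subset J$ for every $f\in\mathcal H_d$.*

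*Proof.* Suppose that $y\in\mathrm{Per}'$ lies in the Fatou set, and work in an affine chart around $y$. By equicontinuity, there is $\rho>0$ with the following property. If $p$ is near $y$ and is fixed by $h=f^n$, then all iterates of $h$ map the ball $B(p,\rho)$ into $B(p,1)$. Put $T=Dh(p)$. The Cauchy estimates give a constant $C$, independent of $p,n,j$, such that
$$\|T^j\|\le C,\qquad |h^j(p+v)-p-T^jv|\le C|v|^2\qquad(|v|\le\rho/2).$$

Choose distinct periodic points $p$ and $p+v$ near $y$, with $|v|\le\rho/2$ and $C|v|<1$. Let $n$ be a common period. Then $|v-T^jv|\le C|v|^2$ for all $j$. Since $T$ has bounded powers, their Cesàro means converge to the projection $\Pi$ onto $\ker(T-I)$ along $\mathrm{im}(T-I)$. Thus $|v-\Pi v|<|v|$, and $\Pi\ne0$.

Take $p$ as the origin. Let $H$ be a limit on $B(0,\rho)$ of a subsequence of the Cesàro means of the maps $h^j$. Then $H\circ h=H$ near $0$, and $DH(0)=\Pi$. So $u=\Pi H(z)$ and $w=(I-\Pi)z$ are local coordinates, and $h$ preserves $u$.

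The derivative of $w\circ h-w$ with respect to $w$ at $0$ is the restriction of $T-I$ to $\mathrm{im}(T-I)$, which is invertible. By the implicit function theorem, $h$ has a fixed point for each small value of $u$. This contradicts Lemma 2.3. $\Box$

*Proof of Theorem 1.2.* By (3), condition (a) implies (d) and (e). Clearly (d) implies (c).

The Julia set is completely invariant, so $f$ maps $\overline{\mathrm{Per}}\cap J$ onto itself. This set lies in both $\Omega$ and $\mathcal R$. Hence each of (c) and (e) implies (b). Finally, (b) implies (a) by Lemma 3.5. $\Box$

### 3.4 Proof of Theorem 1.4

Let $f$ be Axiom A, and let $V$ be the neighborhood of $\Omega=\mathcal R$ given by Lemma 2.1. Choose $\epsilon$ with $\mathcal R_\epsilon\subset V$. If $\tilde f$ is close to $f$, its periodic orbits are $\epsilon$-chains of $f$, so they lie in $V$. Thus $\overline{\mathrm{Per}(\tilde f)}$ is hyperbolic, and $\tilde f$ is Axiom A by Theorem 1.2.

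Apply Lemma 2.2 with $\Lambda=\Omega(f)$, $\eta=\eta_0/2$ and $f_i=\tilde f$. We obtain a continuous map $\Phi$ from $\hat\Omega(f)$ to the full orbits of $\tilde f$. It commutes with the shifts, and it is injective by (1).

The fixed points of $f^n$ are simple. By Lemma 2.3, $\tilde f^n$ has no more fixed points than $f^n$. Hence $\Phi$ maps the periodic orbits of $f$ onto those of $\tilde f$.

Periodic orbits are dense in both natural extensions, since every finite orbit segment in the non-wandering set starts at a limit of periodic points. By compactness, $\Phi$ is a homeomorphism of $\hat\Omega(f)$ onto $\hat\Omega(\tilde f)$. $\Box$

### 3.5 Proof of Theorem 1.5

($\Rightarrow$) Let $f$ be Axiom A. Apply Lemma 2.2 to $\Omega$, with $\eta=\eta_0/2$, and take $B=B_{\delta(\eta)}$. For $g\in B^n$, the $1+d^n+\cdots+d^{kn}$ simple fixed points of $f^n$ continue to distinct fixed points of $f_g$. By Lemma 2.3, these are all the fixed points of $f_g$, and they are simple.

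($\Leftarrow$) By Theorem 1.2, it is enough to prove the next two lemmas.

**Lemma 3.6.** *Suppose that $B$ has the property in Theorem 1.5. Then there is $M$ such that, for every $n$ and every $n$-periodic orbit $p$, the operator $L_p$ is invertible on $n$-periodic sequences and $\|L_p^{-1}\|\le M$.*

*Proof.* Let $w$ be $n$-periodic with $\|w\|\le1$. Represent $p_{i+1}$ by a unit vector $P_{i+1}\in\mathbb C^{k+1}$, and $w_i$ by a vector $W_i\perp P_{i+1}$. Set $a_i=W_iP_{i+1}^*$. There is $0<\rho\le1/2$, depending only on $B$, such that $I+ta_i$ defines an element $g_i(t)\in B$ for $|t|<\rho$.

The fixed points of $f_{g(t)}$ are simple, so they form an unbranched cover of this disk. Hence $p$ continues holomorphically to an $n$-periodic sequence $x(t)$ with $x_{i+1}=g_i(t)(f(x_i))$. The vectors $v_i=x_i'(0)$ satisfy $L_pv=w$. It remains to bound them.

Let $F$ be a homogeneous lift of $f$. Lift $x_0(t)$ holomorphically to $Z_0(t)\in\mathbb C^{k+1}\setminus\{0\}$, and set $Z_{i+1}=(I+ta_i)F(Z_i)$. Then $Z_n=b(t)Z_0$, where $b$ is holomorphic and has no zeros. Multiplying $Z_0$ by a $(d^n-1)$-th root of $1/b$, we may assume $Z_n=Z_0$.

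There is $C\ge1$, depending only on $F$, such that
$$C^{-1}|Z_i|^d\le|Z_{i+1}|\le C|Z_i|^d .$$
Looking at the largest and the smallest of the norms $|Z_i|$, we get $C^{-1}\le|Z_i|\le C$ for all $i$. By the Cauchy estimate, $|v_i|\le C^2/\rho$. Thus $L_p$ is onto a space of the same finite dimension, hence invertible, and we may take $M=C^2/\rho$. $\Box$

The last lemma is a version of the standard criterion for exponential dichotomies (see [H], Section 7.6).

**Lemma 3.7.** *The conclusion of Lemma 3.6 implies that $\overline{\mathrm{Per}}$ is hyperbolic.*

*Proof.* Let $x$ be a full orbit in $\overline{\mathrm{Per}}$. Each finite segment of $x$ is a limit of segments of $n$-periodic orbits, where $n$ may be taken larger than its length. Passing to the limit gives two facts. First, every bounded $w$ equals $L_xv$ for some $v$ with $\|v\|\le M\|w\|$. Second, $\|v\|\le M\|L_xv\|$ whenever $v$ has finite support.

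For a sequence of scalars $\chi_i$, we have
$$(L_x(\chi v))_i=\chi_i(L_xv)_i+(\chi_{i+1}-\chi_i)v_{i+1}.\tag{4}$$
Take $\chi$ finitely supported, equal to $1$ at a given index, and with arbitrarily small increments. Then (4) and the second fact show that $L_x$ is injective on bounded sequences. So $L_x$ is invertible and $\|L_x^{-1}\|\le M$.

Next take $\chi_i=e^{\alpha\min(|i|,N)}$, where $\alpha>0$ and $M(e^\alpha-1)\le1/2$. Then (4) gives $\|\chi v\|\le2M\|\chi L_xv\|$ for bounded $v$. Given $\xi\in T_{x_0}\mathbb P^k$, let $v$ be the bounded sequence for which $L_xv$ equals $\xi$ at $i=-1$ and vanishes elsewhere. Letting $N\to\infty$, we get
$$|v_i|\le2Me^{\alpha}e^{-\alpha|i|}|\xi|.\tag{5}$$

Let $E^s(x)$ consist of the vectors with bounded forward orbit under $Df$. Let $E^u(x)$ consist of those having a bounded backward orbit along $x$. The identity $\xi=v_0-Df(x_{-1})v_{-1}$ shows that these subspaces span $T_{x_0}\mathbb P^k$. By the injectivity of $L_x$, their sum is direct and bounded backward orbits are unique. In particular, $Df$ maps $E^u$ isomorphically onto $E^u$.

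If $\xi\in E^s(x)$, then $v$ is its forward orbit extended by zero. If $\xi\in E^u(x)$, then $(-v_i)_{i<0}$ is its backward orbit. So (5) gives the required exponential estimates. Finally, the projection $\xi\mapsto v_0$ depends continuously on $x$, by the uniform bound and the uniqueness of $v$. $\Box$
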